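\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\H}{\mathbf H}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\dthick}{\delta_{\mathrm{thick}}}
\newcommand{\dthin}{\delta_{\mathrm{thin}}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\SL}{SL}

\title{Hausdorff dimension, geometric limits and Margulis tubes along arbitrary sequences of Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
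\maketitle

\begin{abstract}
Courtois and Guilloux found the asymptotic behaviour of the Hausdorff dimension of limit sets for a diverging sequence of Schottky groups in $\Isom\H^N$ whose limiting action on a real tree is Schottky. We drop all assumptions on the tree. Along a sequence of Kleinian groups of bounded rank, the critical exponent tends to the larger of two numbers, one read on the geometric limits and the other on pairs of Margulis tubes. When both vanish, metric graphs give an asymptotic equivalent. This is unconditional for $N\le3$. It holds for every $N$ if each geometric limit is geometrically finite or has exponent less than $2$. An example with non-free groups shows that some hypothesis is needed in high dimension.
\end{abstract}

\section{Introduction}

The purpose of this paper is to compute the asymptotic behaviour of the Hausdorff dimension of limit sets along a sequence of Schottky groups, however the sequence degenerates.

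By a \emph{Kleinian group} we mean a discrete torsion-free subgroup $\Gamma$ of $\Isom\H^N$. Its critical exponent $\delta(\Gamma)$ is the exponential growth rate of its orbits. As in \cite{CG}, an action of the free group $\F_r=\langle s_1,\dots,s_r\rangle$ on $\H^N$ or on a real tree is \emph{Schottky} if its orbit maps are quasi-isometric embeddings. The critical exponent is then the Hausdorff dimension of the limit set $\Lambda$, and it varies continuously with the Schottky representation \cite{Bowen,Sul}.

A sequence $\rho_k:\F_r\to\Isom\H^N$ \emph{diverges} if $r_k=\inf_x\max_jd(x,\rho_k(s_j)x)$ tends to infinity. Fix a non-principal ultrafilter $\omega$. Once distances are divided by $r_k$, such a sequence converges along $\omega$ to an action $\rho_\infty$ on a minimal real tree. Our starting point is the following result.

\begin{theorem}[Courtois--Guilloux \cite{CG}]\label{thm:CG}
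If $\rho_\infty$ is Schottky, then $\lim_\omega r_k\Hdim\Lambda_{\rho_k}=\Hdim\Lambda_{\rho_\infty}$.
\end{theorem}

This explains an example of McMullen \cite{McM3} and extends work of Dang and Mehmeti \cite{DM}. Li, Matheus, Pan and Tao \cite{LMPT} obtained error terms for $N\le3$, and Lejtreger and Lema \cite{LL} a version in higher rank. In all these results the dimension tends to $0$ and is governed by a finite graph.

\subsection{A variation on McMullen's example}

The following example shows what can happen when $\rho_\infty$ is not Schottky.

\begin{example}\label{ex:pants}
Fix $\lambda>0$. Let $\Gamma_k=\langle a,b\rangle<\Isom\H^2$ uniformize the three-funnel surface whose boundary geodesics $a,b,ab$ have lengths $e^{-k},e^{-k},2\lambda k$. The sequence diverges. For every $\lambda$, the limit tree is the Bass--Serre tree of $\langle a\rangle*\langle b\rangle$ with edges of length $1$. However,
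$$\Hdim\Lambda_{\Gamma_k}\longrightarrow\frac1{2+\lambda};$$
see Example \ref{ex:pants2}. So the limit tree does not determine the answer.
\end{example}

We need two other invariants. Fix a Margulis constant $\epsilon$, and put
$$n(x)=\#\{g\in\Gamma:\ d(x,gx)<\epsilon\}.$$
The connected components of $\{n>1\}\subset\H^N$ are the \emph{thin components} of $\Gamma$. A \emph{geometric limit} of a sequence $(\Gamma_k)$ is its limit along $\omega$ as seen from points $x_k$ at which $n$ stays bounded (Section \ref{sec:limits}).

\begin{definition}
Let $(\Gamma_k)$ be a sequence of non-elementary Kleinian groups in $\Isom\H^N$.
\begin{itemize}
\item $\dthick$ is the supremum of the critical exponents of the non-elementary geometric limits, and is $0$ if there is none.
\item $\dthin$ is the infimum of the $s\ge0$ for which there is a constant $C$ such that, for $\omega$-almost every $k$,
\begin{equation}\label{eq:thin}
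n(x)\,n(y)\le C e^{2s\,d(x,y)}
\end{equation}
whenever $x$ and $y$ lie in different thin components of $\Gamma_k$.
\end{itemize}
\end{definition}

We write $\ell(g)$ for the translation length of $g$, and consider the condition
\begin{itemize}
\item[(H)] every geometric limit is geometrically finite or has critical exponent less than $2$.
\end{itemize}
Elementary groups count as geometrically finite.

\begin{theorem}\label{thm:main}
Let $(\Gamma_k)$ be any sequence of non-elementary Kleinian groups in $\Isom\H^N$, each generated by $r$ elements. If $N\ge4$, assume {\rm(H)}.
\begin{enumerate}
\item We have
\begin{equation}\label{eq:main}
\lim_\omega\delta(\Gamma_k)=\max(\dthick,\dthin).
\end{equation}
\item Suppose that this number is $0$. Then almost every $\Gamma_k$ is Schottky and has a Schottky action on a metric tree $T_k$ such that $\ell\le\ell_{T_k}\le(1+o(1))\,\ell$ uniformly on $\Gamma_k$, and
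$$\lim_\omega\ \Hdim\Lambda_{\Gamma_k}\big/\Hdim\partial T_k=1.$$
\end{enumerate}
\end{theorem}

For $N\le3$ this gives an asymptotic equivalent of $\Hdim\Lambda_{\rho_k}$ for \emph{every} sequence of Schottky representations of $\F_r$. In any dimension, with no hypothesis, \eqref{eq:main} holds as soon as one of its two sides is less than $2$, because the inequality $\ge$ always holds (Corollary \ref{cor:lower}). In particular, the dimension tends to $0$ exactly when all geometric limits are elementary and $\dthin=0$. The first item is our main result. The second completes it so that it contains Theorem \ref{thm:CG} (Remark \ref{rem:CG}).

In low dimension, $\dthin$ can be read on the short closed geodesics. Write $A_a$ for the axis of $a$.

\begin{proposition}\label{prop:low}
Let $N\le3$, and let the $\Gamma_k$ preserve orientation and have no parabolics. Then $\dthin$ is the infimum of the $s\ge0$ for which there is a constant $C$ such that, for almost every $k$,
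$$\log\frac1{\ell(a)}+\log\frac1{\ell(b)}\le 2s\,d(A_a,A_b)+C$$
for all non-trivial $a,b\in\Gamma_k$ with distinct axes and translation lengths less than $\epsilon$.
\end{proposition}

\begin{remark}
For convergent sequences, the closest earlier results are the lower semicontinuity of Bishop and Jones \cite{BJ}, the continuity theorems under strong convergence of Canary and Taylor \cite{CT} and McMullen \cite{McM1}, and Cavallucci's theorem for convex cores of bounded diameter \cite{Cav}. McMullen also showed that, below $1$, the dimension can jump under strong convergence. Formula \eqref{eq:main} computes such jumps, and it requires no convergence of the representations.
\end{remark}

\subsection{Sequences of groups of bounded rank}

The work lies in the inequality $\le$ of \eqref{eq:main}. A geometric limit need not be finitely generated, and there may be infinitely many of them. We proceed in three steps.
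\begin{enumerate}
\item Under (H), each finite subset of a geometric limit lies in a malnormal geometrically finite subgroup (Section \ref{sec:malnormal}).
\item Finitely many such subgroups suffice. The geodesics of $\Gamma_k$ run through boundedly many bounded regions, thin components and long corridors (Section \ref{sec:structure}).
\item We count these geodesics. Passing through a point $y$ of a thin component offers about $n(y)$ choices, and \eqref{eq:thin} pays for them with the time between two passages (Section \ref{sec:count}).
\end{enumerate}

\subsection{The hypothesis in high dimension}

One would like \eqref{eq:main} to hold without (H) in every dimension. This is false.

\begin{theorem}\label{thm:counter}
For some $N$ and $r$ there are convex cocompact Kleinian groups $\Gamma_k<\Isom\H^N$, each generated by $r$ elements, with $\lim_\omega\delta(\Gamma_k)>\max(\dthick,\dthin)$.
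\end{theorem}

These groups are not free. We leave open whether \eqref{eq:main} can fail for Schottky groups. That would require $N\ge4$ and a geometrically infinite geometric limit of exponent at least $2$.

\tableofcontents

\section{Hyperbolic geometry}

This section gathers the standard facts that we use; see \cite{CDP,Bowditch}. We fix $o\in\H^N$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Quasi-geodesics and convex sets}

The Gromov product $\langle x,y\rangle_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ equals $d(z,[x,y])$ up to a universal constant. Points $z_0,\dots,z_m$ \emph{follow} a geodesic segment $\sigma$ at distance $D$ if there are times $t_0\le\dots\le t_m$ with $d(z_j,\sigma(t_j))\le D$.
\begin{itemize}
\item[(F1)] For each $K$ there are $L,K'$ such that a path which is a $K$-quasi-geodesic on every interval of length $L$ is a $K'$-quasi-geodesic. Points met in order on a $K'$-quasi-geodesic follow the segment joining its endpoints, at a distance depending only on $K'$.
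\item[(F2)] The closed convex hull of a $K$-quasi-convex set lies within a distance of it that depends only on $K$ and $N$.
\item[(F3)] The projection $\pi$ to a closed convex set is $1$-Lipschitz. If $d(\pi x,\pi y)\ge c$, then $d(x,\pi x)+d(\pi x,\pi y)+d(\pi y,y)\le d(x,y)+C$, where $C$ depends only on $c$. The same inequality holds with a universal $C$ if $y=\pi y$.
\end{itemize}

\subsection{Thin components}

Choose $\epsilon$ so that the elements of a Kleinian group $\Gamma$ that move a given point by at most $2\epsilon$ generate an elementary group. For a subgroup $E$, put $n_E(x)=\#\{g\in E:d(x,gx)<\epsilon\}$. A point is \emph{thick} if $n(x)=1$. For each $R$ there is $C_R$ such that, for all $x,y$,
\begin{equation}\label{eq:pack}
\#\{g\in E: d(x,gy)\le R\}\le C_R\,n_E(x),\qquad n_E(y)\le C_R\,n_E(x)\ \text{ if }d(x,y)\le R.
\end{equation}
Indeed, cover the $R$-ball about $y$ by sets of diameter less than $\epsilon$. Each contains at most $n_E(x)$ points $g^{-1}x$. This gives the first inequality, which implies the second. Also, by looking at powers, a non-trivial element moves $x$ by at least $\epsilon/n(x)$.

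Each non-trivial element lies in a unique maximal elementary subgroup $E$. This subgroup is its own normalizer, and it fixes a point $\xi_E\in\partial\H^N$. It is cyclic loxodromic or parabolic, and it has an abelian subgroup of index bounded in terms of $N$. So there is $m_N$ such that two non-trivial elements lie in the same $E$ if and only if their $m_N$-th powers commute.

The thin components are the non-empty sets $U(E)=\{n_E>1\}$. They are open and at mutual distance at least $\epsilon/2$. The function $n_E$ is non-decreasing along rays towards $\xi_E$. By thinness of triangles, the $U(E)$ are therefore uniformly quasi-convex, and
\begin{equation}\label{eq:between}
\min(n_E(y),n_E(y'))\le C_R\,n_E(z)\quad\text{if }d(z,[y,y'])\le R.
\end{equation}

A Kleinian group $H$ is \emph{geometrically finite} if the thick points of the closed convex hull of $Ho$ lie within bounded distance of $Ho$. This agrees with the usual definitions. Such groups are finitely generated.

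\subsection{Geometric limits}\label{sec:limits}

Given a sequence $(\Gamma_k)$, we often omit the index $k$. Statements are meant for $\omega$-almost every $k$. Limits and boundedness are meant along $\omega$. Constants do not depend on $k$ unless written $C_k$.

A \emph{base point} is a sequence $x_k$ with $n(x_k)$ bounded. Choose isometries $\phi_k$ sending $o$ to $x_k$. The associated \emph{geometric limit} $G$ consists of the limits of $\phi_k^{-1}g_k\phi_k$, where $g_k\in\Gamma_k$ and $d(x_k,g_kx_k)$ is bounded. Non-trivial elements move $x_k$ by a definite amount. So $G$ is discrete, and each $g\in G$ comes from an essentially unique sequence, which we denote by $g_k$. We have $(gh)_k=g_kh_k$. Hence $G$ is torsion-free, and non-trivial elements $g,h$ lie in the same maximal elementary subgroup if and only if $g_k,h_k$ do. A maximal elementary subgroup $P\ne1$ of $G$ thus determines a maximal elementary subgroup $P_k$ of $\Gamma_k$.

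\section{Lower bounds}

The thin components obey a universal inequality, whatever the rank.

\begin{proposition}\label{prop:universal}
If $x,y$ lie in different thin components of a non-elementary Kleinian group $\Gamma$, then $n(x)n(y)\le Ce^{2\delta(\Gamma)d(x,y)}$, where $C$ depends only on $N$.
\end{proposition}

\begin{proof}
Let $(\mu_z)$ be an invariant conformal density of dimension $\delta=\delta(\Gamma)\le N-1$ \cite{Sul}. Choose a thick point $p\in[x,y]$. Split $\partial\H^N$ into two hemispheres as seen from $p$, with $S^+$ facing $y$ and $S^-$ facing $x$. Put $m^\pm=\mu_p(S^\pm)$.

Consider the $n(x)$ elements $a$ with $d(x,ax)<\epsilon$. If $\xi\in aS^+$, then $ap$ is within bounded distance of the point of $[x,\xi)$ at distance $d(x,p)$ from $x$. So $aS^+\cap a'S^+\ne\emptyset$ implies $d(ap,a'p)\le C$. By \eqref{eq:pack}, each set $aS^+$ meets at most $M=M(N)$ of these sets. In particular, all but $M$ of them lie in $S^-$. Since $\mu_p(aS^+)\ge e^{-\delta d(p,ap)}m^+$, we get the first inequality below, and the second is symmetric:
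$$Mm^-\ge(n(x)-M)e^{-\delta(2d(x,p)+\epsilon)}m^+,\qquad Mm^+\ge(n(y)-M)e^{-\delta(2d(y,p)+\epsilon)}m^-.$$
If $n(x),n(y)\ge2M$, both masses are positive, and multiplying gives the claim. If $n(x)\ge2M>n(y)$, choose $b\ne1$ with $d(y,by)<\epsilon$ and apply the previous case to $x$ and $bx$. These points lie in different thin components, at distance at most $2d(x,y)+\epsilon$. The remaining cases are symmetric or trivial.
\end{proof}

\begin{corollary}\label{cor:lower}
Every sequence of non-elementary Kleinian groups in $\Isom\H^N$ satisfies $\lim_\omega\delta(\Gamma_k)\ge\max(\dthick,\dthin)$.
\end{corollary}

\begin{proof}
The proposition deals with $\dthin$. Let $G$ be a non-elementary geometric limit. Normalize conformal densities of $\Gamma_k$ of dimension $\delta(\Gamma_k)$ to have mass $1$ at the base point. Their limit is a $G$-invariant conformal density of dimension $\lim_\omega\delta(\Gamma_k)$. The dimension of such a density is at least $\delta(G)$ \cite{Sul}.
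\end{proof}

\section{Malnormal closures in groups of exponent less than two}\label{sec:malnormal}

A subgroup $H<G$ is \emph{malnormal} if $gHg^{-1}\cap H\neq1$ implies $g\in H$. This section proves the following tool.

\begin{proposition}\label{prop:malnormal}
Let $G$ be a Kleinian group with $\delta(G)<2$, and let $S\subset G$ be finite. The smallest malnormal subgroup $H$ of $G$ containing $S$ is geometrically finite.
\end{proposition}

The case $G=\langle S\rangle$ is a statement conjectured by M.~Kapovich. For $N=3$ it follows from tameness and \cite{BJ}, and for $\delta<1$ it is a theorem of Liu and Wang \cite{LW}. Our group $H$ is not known in advance to be finitely generated, so we give a complete proof. Two ideas are borrowed. Lipschitz functions at infinity give $\ell^2$-cocycles, as in Bourdon and Pajot \cite{BP}. Cocycles are determined across infinite intersections of conjugates, as in Peterson and Thom \cite{PT}.

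We may assume $\langle S\rangle\ne1$. Then $H$ is the union of groups $H_j$ with
$$H_0=\langle S\rangle,\qquad H_{j+1}=\langle H_j,g_j\rangle,\qquad g_jH_jg_j^{-1}\cap H_j\ne1.$$
Put $O=Ho$ and $R_S=\max_{g\in S}d(o,go)$. In this section, thickness refers to $H$.

\subsection{Test functions and test measures}

Let $v_x(p)\in T_x\H^N$ be the vector of length $\tanh d(x,p)$ pointing to $p$. This is the Klein model centred at $x$. The law of cosines gives $1-v_x(p)\cdot v_x(q)=\cosh d(p,q)/(\cosh d(x,p)\cosh d(x,q))$. Hence
\begin{equation}\label{eq:visual}
|v_x(p)-v_x(q)|\le3e^{-\langle p,q\rangle_x}\le3e^{d(p,q)-d(x,p)}.
\end{equation}

\begin{lemma}\label{lem:chain}
For all $x\in\H^N$ and $\eta>0$, any two points of $O$ are joined by a finite sequence $(p_i)$ in $O$ such that the sum of $|v_x(p_i)-v_x(p_{i+1})|$ over the steps with $d(p_i,p_{i+1})>R_S$ is less than $\eta$.
\end{lemma}

\begin{proof}
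Being so joined for all $x,\eta$ is an $H$-invariant equivalence relation on $O$, and $H_0o$ lies in one class. Suppose that $H_jo$ lies in one class, and take $1\ne h\in H_j\cap g_jH_jg_j^{-1}$. As $m\to\infty$, the points $h^mo\in H_jo$ and $h^mg_jo\in g_jH_jo$ go to infinity at constant mutual distance. By \eqref{eq:visual}, $o$ is equivalent to $g_jo$. So $H_{j+1}o$ lies in one class.
\end{proof}

Fix $R_0$ with $\tanh R_0\ge0.99$ and $3e^{R_S-R_0}\le0.01$. Let $W$ be the set of thick points of the closed convex hull of $O$ at distance at least $R_0$ from $O$. The choices below are made at one point of each $H$-orbit in $W$ and extended equivariantly.

Fix $s\in(\delta(G),2)$. Let $\mu_x$ be the finite measure on $O$ giving mass $e^{-sd(x,p)}$ to $p$. For $x\in W$, the pigeonhole principle gives a unit vector $\zeta_x$ such that
$$O_x=\{p\in O:|v_x(p)-\zeta_x|\le0.1\}\quad\text{satisfies}\quad\mu_x(O_x)\ge c\,\mu_x(O).$$
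We say that $x$ \emph{faces} $y$ if $|v_x(y)-\zeta_x|\le0.2$. Let $O'_x$ be the set of points of $O$ that $x$ does not face.

\begin{lemma}\label{lem:test}
For each $x\in W$ there are a function $u_x$ on $\H^N$ and a finitely supported signed measure $\nu_x$ on $O$ such that, with $C$ independent of $x$:
\begin{enumerate}
\item[(a)] $\nu_x(O)=0$ and $\nu_x(u_x)=1$;
\item[(b)] $|u_x(p)-u_x(q)|\le30e^{-\langle p,q\rangle_x}$;
\item[(c)] $|\nu_x|\{p:\langle p,y\rangle_x\ge\tau\}\le Ce^{-\tau}$ for all $y\in\H^N$ and $\tau\ge0$;
\item[(d)] $u_x$ and $\nu_x$ vanish at the points $p$ with $|v_x(p)-\zeta_x|\le0.4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The origin lies in the closed convex hull of $v_x(O)$, whose points have norm at least $0.99$. So there are $p_*,q_*\in O$ with $|v_x(p_*)-\zeta_x|\ge1$ and $|v_x(q_*)-v_x(p_*)|\ge1$. Put $f(p)=|v_x(p)-v_x(p_*)|$. Join $p_*$ to $q_*$ by Lemma \ref{lem:chain} with $\eta=0.01$. For every $t\in[0,1]$ outside a set of measure at most $0.01$, there is a first point $p(t)$ of the sequence with
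$$|t-f(p(t))|\le3e^{R_S-d(x,p(t))}\le0.01.$$
Let $\nu^+$ and $\nu^-$ be the images under $t\mapsto p(t)$ of the normalized Lebesgue measures on these $t$ in $[0,0.1]$ and in $[0.4,0.5]$. Put $\nu_x=\nu^+-\nu^-$. Let $u_x$ be $1$ where $f\le0.2$, be $0$ where $f\ge0.3$, and be affine in $f$ in between. Then (a), (b) and (d) are immediate.

If $\langle p(t),y\rangle_x\ge\tau$, then $d(x,p(t))\ge\tau$ and $|f(p(t))-f(y)|\le3e^{-\tau}$. Hence $|t-f(y)|\le Ce^{-\tau}$, which gives (c).
\end{proof}

\subsection{Almost orthogonality}

For $x,y\in W$, put $A(x,y)=\sum_{g\in H}\nu_{gy}(u_x)^2$.

\begin{lemma}\label{lem:orth}
\begin{enumerate}
\item There is $C_0$ with $A(x,x)\le C_0$ for all $x\in W$.
\item For each $x\in W$ there is $C_x$ such that $A(x,y)\le C_x\mu_y(O)$ and $A(y,x)\le C_x\mu_y(O'_y)$ for all $y\in W$ far enough from $O$.
\item The product $\mu_y(O)\mu_y(O'_y)$ tends to $0$ as $d(y,O)\to\infty$ in $W$.
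\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=d(x,y)$, so that $\langle p,y\rangle_x+\langle p,x\rangle_y=d$ for every $p$. By (a), (b) and (c),
\begin{equation}\label{eq:pair}
|\nu_y(u_x)|\le\int|u_x(p)-u_x(y)|\,d|\nu_y|(p)\le30e^{-d}\int e^{\langle p,x\rangle_y}\,d|\nu_y|(p)\le C(1+d)e^{-d}.
\end{equation}

\textbf{Point 1.} Suppose that $x$ and $y$ face each other. For $p$ in the support of $\nu_y$, (d) and \eqref{eq:visual} give $e^{\langle p,x\rangle_y}\le15$, hence $|v_x(p)-v_x(y)|\le45e^{-d}$. By (d) again, $\nu_y(u_x)=0$ if $d\ge6$.

Now consider the $g$ such that $d(x,gx)\in[m,m+1)$ and $gx$ does not face $x$. For $p\in O_{gx}$, \eqref{eq:visual} shows that $gx$ is within bounded distance of $[x,p]$. So $gx$ lies in a ball of bounded radius determined by $p$ and $m$. As $x$ is thick, the sets $O_{gx}$ have bounded overlap. Each has $\mu_x$-mass at least $ce^{-s(m+1)}\mu_x(O)$. So there are at most $Ce^{sm}$ such $g$. The $g$ for which $x$ does not face $gx$ are their inverses. Therefore $A(x,x)\le C\sum_m(1+m)^2e^{(s-2)m}$.

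\textbf{Point 2.} By \eqref{eq:pair}, $\nu_{gy}(u_x)^2\le C_xe^{-sd(y,g^{-1}o)}$, which gives the first bound. The measure $\nu_{gx}$ is supported within a distance of $go$ that depends only on $x$. So (a) and (b) give $|\nu_{gx}(u_y)|\le C_xe^{-d(y,go)}$. If $y$ is far from $O$ and faces $go$, this term vanishes by (d) and \eqref{eq:visual}. This gives the second bound.

\textbf{Point 3.} If $p\in O_y$ and $q\in O'_y$, then $\langle p,q\rangle_y$ is bounded. Write $(p,q)=(ho,hgo)$. For a given $g$, the thick point $h^{-1}y$ lies near $[o,go]$, which leaves at most $C(1+d(o,go))$ values of $h$. Therefore
$$\mu_y(O_y)\mu_y(O'_y)\le C\sum_{d(o,go)\ge2d(y,O)-C}(1+d(o,go))e^{-sd(o,go)}.$$
This is the tail of a convergent series.
\end{proof}

\subsection{Proof of Proposition \ref{prop:malnormal}}

Let $V\subset\ell^2(H)^m$ be a closed subspace invariant under left translations. Its von Neumann dimension is $\dim V=\sum_i\|P_Ve_i\|^2$, where $P_V$ is the orthogonal projection and $e_i$ is the indicator function of $(1,i)$. If there is a bounded equivariant map $V\to V'$, then $\dim V\le\dim V'$ when the map is injective, and $\dim V\ge\dim V'$ when it has dense image \cite[Theorem 1.12]{Luck}.

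Suppose that $H$ is not geometrically finite, so that $W$ contains points arbitrarily far from $O$. Fix $m$. By points 2 and 3 of Lemma \ref{lem:orth}, we can choose successively $x_1,\dots,x_m\in W$ and $\lambda_1,\dots,\lambda_m>0$ with $(\lambda_i/\lambda_l)^2A(x_i,x_l)\le1/m$ for $i\ne l$. Define $a_i\in\ell^2(H)^m$ by
$$a_i(g,l)=(\lambda_i/\lambda_l)\,\nu_{gx_l}(u_{x_i}).$$
Then $\|a_i\|^2\le C_0+1$ and $\langle a_i,e_i\rangle=1$. Any $V$ containing all the $a_i$ therefore has $\dim V\ge m/(C_0+1)$.

Choose $j$ such that all the $\nu_{x_i}$ are supported in $H_jo$. Let $\mathcal Z$ be the space of maps $b:H_j\to\ell^2(H)$ satisfying
$$b(hh')(g)=b(h)(g)+b(h')(gh).$$
Evaluation on a finite generating set of $H_j$ makes $\mathcal Z$ a closed invariant subspace of a power of $\ell^2(H)$. Each map $b\mapsto b(h)$ is bounded and equivariant.

Suppose that $b$ vanishes on $H_i$, with $i<j$. There are $h,h'\in H_i\setminus\{1\}$ with $hg_i=g_ih'$, and so $b(g_i)(gh)=b(g_i)(g)$ for all $g$. Since $h$ has infinite order, $b(g_i)=0$. Thus restriction to $S$ is injective on $\mathcal Z$, and $\dim\mathcal Z\le\#S$.

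Finally, consider the bounded equivariant map $\Psi:\mathcal Z\to\ell^2(H)^m$ given by
$$\Psi(b)(g,l)=\lambda_l^{-1}\sum_h\nu_{x_l}(\{ho\})\,b(h)(g).$$
The formula $b_i(h)(g)=\lambda_i\big(u_{x_i}(gho)-u_{x_i}(go)\big)$ defines an element of $\mathcal Z$, by (b) and $\delta(H)<2$. By (a), $\Psi(b_i)=a_i$. Hence $m\le(C_0+1)\#S$, which is absurd for large $m$. \qed

\section{Blocks and networks}\label{sec:structure}

In this section the $\Gamma_k$ are non-elementary, are generated by $r$ elements, and satisfy (H). By Proposition \ref{prop:malnormal}, every finite subset of a geometric limit lies in a malnormal geometrically finite subgroup. Our aim is the following description of geodesics.

\begin{theorem}\label{thm:structure}
There are a constant $D$, base points $x^1,\dots,x^p$ with $d(x^i,\Gamma x^j)\to\infty$ for $i\ne j$, and a set of pairs of points of $Z=\bigcup_i\Gamma x^i$, called \emph{bridges}, with the following properties.

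Each point belongs to at most $D$ bridges. For each $g\in\Gamma$ there are points $x^1=z_0,\dots,z_m=gx^1$ of $Z$ that follow $[x^1,gx^1]$ at distance $D$. Any two consecutive points are at distance at most $D$, or form a bridge, or lie within $D$ of the same thin component.
\end{theorem}

\subsection{Blocks}

Let $H$ be geometrically finite and let $D>0$. Define a graph $Y(H)$ whose vertex set is the disjoint union of $Ho$ and of the sets $U(P)$, for $P$ maximal parabolic in $H$. Two vertices at distance less than $D$ are adjacent, unless they belong to two different sets $U(P)$. We write $d_Y$ for the combinatorial distance in a graph.

\begin{lemma}\label{lem:limitgraph}
For $D$ large there is $K$ with $d_Y\le Kd+K$ on $Y(H)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection to the closed convex hull $\mathcal C$ of $Ho$. It is equivariant and $1$-Lipschitz, so it maps each thin component into itself. Each thin component therefore contains $o$ or has a boundary point in $\mathcal C$. Boundary points are thick, so there are finitely many orbits of thin components. Those of loxodromic type are bounded modulo $H$. Hence, for some $R$, every point of $\mathcal C$ lies in some $U(P)$ or within $R$ of $Ho$.

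Take two vertices in $\mathcal C$, and subdivide the segment between them into steps of length at most $\epsilon/4$. Replace each point that lies in no $U(P)$ by an orbit point within $R$. For $D>2R+\epsilon$ this is a path in $Y(H)$, which gives the bound. For two vertices of the same $U(P)$, the bound follows from quasi-convexity. For any other pair $v,v'$, pass through $\pi v$ and $\pi v'$ and use (F3).
\end{proof}

\begin{definition}
A \emph{system} consists of finitely many base points $x^i$ with $d(x^i,\Gamma x^j)\to\infty$ for $i\ne j$, malnormal geometrically finite subgroups $H^i$ of the associated limits $G^i$, and a large $D$ as in Lemma \ref{lem:limitgraph}. We \emph{enlarge} a system by adding base points and increasing the $H^i$ and $D$.
\end{definition}

A maximal parabolic subgroup $P$ of $H^i$ is maximal elementary in $G^i$. Indeed, let $\hat P\supset P$ be maximal elementary in $G^i$. By malnormality, $H^i$ contains a normal abelian subgroup of finite index of $\hat P$, and then all of $\hat P$.

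Let $\mathcal P^i$ be the finite set of these $P$ with $d(o,U(P))<D$. It meets every conjugacy class of maximal parabolic subgroups of $H^i$. A system defines a $\Gamma$-graph $Y$ as follows. Its \emph{orbit vertices} are the points of $\bigcup_i\Gamma x^i$. Its \emph{thin vertices} are the points of the translates of the $U(P_k)$, for $P\in\mathcal P^i$. Its edges are the translates of the following:
\begin{itemize}
\item $x^i$ is joined to $h_kx^i$, for $h\in H^i$ with $d(o,ho)<D$;
\item $x^i$ is joined to the points of $U(P_k)$ at distance less than $D$ from it, for $P\in\mathcal P^i$;
\item two points of the same $U(P_k)$ at distance less than $D$ are joined.
\end{itemize}
A \emph{block} is a connected component $B$ of $Y$. Let $\Gamma_B$ be its stabilizer and $Q_B$ the closed convex hull of its vertices. Blocks can only grow when the system is enlarged.

\begin{lemma}\label{lem:block}
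There is $K$ such that $d_Y\le Kd+K$ on every block $B$. Moreover, $Q_B$ lies within bounded distance of $B$, and $n$ is bounded on the frontier of $Q_B$.
\end{lemma}

\begin{proof}
By (F1), it is enough to find $K$ such that the inequality holds for every sequence of pairs $v,v'$ with $d_Y(v,v')$ bounded. Join $v$ to $v'$ by a path of bounded length. If it has no orbit vertex, it stays in one thin component, and quasi-convexity applies. Otherwise, translate it so that it passes through some $x^i$.

We claim that each of its vertices has the form $h_kx^i$ with $h\in H^i$, or lies in $U(P_k)$ with $P$ maximal parabolic in $H^i$. Argue by induction along the path. The only case to check is an edge from a point of $U(P_k)$ to an orbit vertex $\gamma x^j$. This vertex is at bounded distance from $x^i$, so $j=i$ and $\gamma=g_k$ with $g\in G^i$. By the definition of the edges, $P_k=g_kP'_kg_k^{-1}$ with $P'\in\mathcal P^i$. Thus $P=gP'g^{-1}$, and malnormality gives $g\in H^i$.

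If $v\in U(P_k)$, its limit is moved by at most $\epsilon$ by a non-trivial element of $P$. Moving a distance $1$ towards $\xi_P$ gives a point of $U(P)$. So the limits of $v$ and $v'$ are within $1$ of corresponding vertices of $Y(H^i)$. Join these by Lemma \ref{lem:limitgraph}. The path involves finitely many strict inequalities, so the substitutions $ho\mapsto h_kx^i$ and $w\mapsto\phi_kw$ turn it into a path of $Y$. Its ends are equal or adjacent to $v,v'$. This proves the inequality.

Blocks are therefore uniformly quasi-convex, and (F2) gives the second assertion. Finally, let $x\in Q_B$ have $n(x)$ large, and let $v\in B$ be near $x$. By \eqref{eq:pack}, $v$ lies in the same thin component as $x$, and $n(v)$ is too large for $v$ to be an orbit vertex. So this component lies in $B$, and $x$ is interior to $Q_B$.
\end{proof}

\begin{lemma}\label{lem:merge}
\begin{enumerate}
\item If $d(Q_B,Q_{B'})$ is bounded, then $B$ and $B'$ lie in one block of an enlarged system.
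\item If $g\ne1$ moves some point by a bounded amount, then $g$ stabilizes a block of an enlarged system.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be any base point. After adding it to the system if necessary, and translating, we may assume that it is at bounded distance from some $x^i$. We make two observations.

First, an orbit vertex at bounded distance from $x$ is $h_kx^i$ with $h\in G^i$. Enlarging $H^i$ to contain $h$ puts this vertex in the block of $x^i$.

Second, let $U(E)$ be at bounded distance from $x$, with $\sup n_E\to\infty$. Some $h_k\in E\setminus\{1\}$ has a limit $h\in G^i$. If $h$ were loxodromic, $x$ would be at bounded distance from the axis of $E$, on which $n_E$ is maximal. This would contradict \eqref{eq:pack}. So $h$ is parabolic, and enlarging $H^i$ to contain $h$ puts $U(E)$ in the block of $x^i$. Note that $\sup n_E\to\infty$ for all the thin components occurring in $Y$.

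For point 1, take $v\in B$ and $v'\in B'$ at bounded distance. If $n(v)\to\infty$, they are thin vertices of the same thin component, and $B=B'$. Otherwise, apply the observations with $x=v$.

For point 2, let $d(y,gy)$ be bounded. If $n(y)$ is bounded, take $x=y$ and apply the first observation to $gx^i$. Otherwise, $y$ and $gy$ lie in the same $U(E)$, so $g\in E$. Apply the second observation with $x$ a boundary point of $U(E)$.
\end{proof}

\subsection{Networks}

We now connect blocks by long geodesics. The shortening argument is modelled on Kapovich and Weidmann \cite{KW} and on minimal carrier graphs \cite{BS}.

\begin{definition}
A \emph{network} for a system is a connected $\Gamma$-graph with finite quotient and trivial edge stabilizers, whose vertices are labelled equivariantly. A vertex $v$ is labelled either by a point of $\H^N$, and has trivial stabilizer, or by a block $B$, and has stabilizer $\Gamma_B$. Write $Q_v$ for that point or for $Q_B$.

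An edge from $v$ to $w$ has length $d(Q_v,Q_w)$. The \emph{length} of the network is the sum over the orbits of edges. Its \emph{type} is $(p,q)$, where $p$ counts the orbits of block vertices and $q$ is the first Betti number of the quotient.
\end{definition}

By lifting a maximal tree of the quotient, one sees that a network of type $(p,q)$ exists if and only if $\Gamma$ is generated by the stabilizers of $p$ blocks and $q$ further elements. Type $(0,r)$ occurs. Fix a system and a type that occurs for it, with $p+2q$ minimal over all systems.

\begin{lemma}\label{lem:long}
There is a network of this type, with boundedly many orbits of edges, whose length is within a constant of the infimum, and whose edge lengths all tend to infinity.
\end{lemma}

\begin{proof}
Take a network with length within $1$ of the infimum. Point vertices of valence at most $2$ can be removed without increasing the length. The quotient then has bounded size, so it is independent of $k$. Call an edge \emph{short} if its length is bounded.

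Suppose that the short edges of the quotient contain a cycle, or a path between two block vertices. Choose such a cycle or path that is minimal. Then choose a maximal tree containing the path, or all but one edge of the cycle. There are three cases.
\begin{itemize}
\item A path joins two block vertices through point vertices. By Lemma \ref{lem:merge}, the two blocks can be replaced by one. This gives type $(p-1,q)$.
\item A cycle passes through exactly one block vertex $B$. Its generator $g$ has $d(Q_B,gQ_B)$ bounded. By Lemma \ref{lem:merge}, $\Gamma_B$ and $g$ stabilize one larger block. This gives type $(p,q-1)$.
\item A cycle has only point vertices. Its generator is trivial or, by Lemma \ref{lem:merge}, stabilizes a block after enlargement. This gives type $(p,q-1)$ or $(p+1,q-1)$.
\end{itemize}
Each case contradicts minimality. So the short edges form trees, each with at most one block vertex. Collapse each tree to its block vertex, or to any of its vertices if it has none. Each remaining edge grows by at most a constant. The total length stays at least the infimum, so none shrinks by more than a constant.
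\end{proof}

Fix such a network, and let $L_k\to\infty$ be a lower bound for its edge lengths. Realize each edge by the shortest segment between its two convex sets, and call the ends of this segment its \emph{feet}. An edge path without backtracking gives a \emph{broken line}, made of these segments and of the segments in the sets $Q_v$ that join consecutive feet. We allow it to start and end at any points of the first and last $Q_v$.

\begin{lemma}\label{lem:broken}
Broken lines are uniform quasi-geodesics. The network is a tree, and $n$ is bounded at the feet.
\end{lemma}

\begin{proof}
Let $e\ne e'$ be oriented edges leaving $v$, with feet $f,f'\in Q_v$. Let $a,a'$ be their points at distance $t_0$ from $Q_v$. We claim that $d(a,a')\ge c$ if the constant $t_0$ is large enough.

Suppose first that $e'=he$ with $h\ne1$. Then $v$ is a block vertex, and $n(f)$ is bounded by Lemma \ref{lem:block}. So $d(a,a')\ge d(f,hf)\ge c$.

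Otherwise, suppose that $d(a,a')\le1$. Add a point vertex at $a$, join it to $v$, and let $e,e'$ start from it instead of $v$. Do this equivariantly. The type is unchanged, and the length drops by at least $t_0-1$. This is impossible for large $t_0$.

Apply (F3) to the $t_0$-neighbourhood of $Q_v$. It shows that the line formed by $e$, $[f,f']$ and $e'$ is longer than the geodesic by at most a constant. Since $L_k\to\infty$, (F1) shows that broken lines are uniform quasi-geodesics. In particular the network has no cycle. A point vertex is moved at least $cL_k$ by every non-trivial element, so it is thick. Feet on blocks are covered by Lemma \ref{lem:block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $Z$ consist of the orbit vertices of $Y$ and the feet. It is a union of boundedly many orbits on which $n$ is bounded. The bridges are the pairs of feet of the edges. Choose $x^1\in Z$ in some $Q_v$.

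The corners of the broken line from $x^1$ to $gx^1$ follow $[x^1,gx^1]$ at bounded distance. Each segment $[f,f']$ of this line inside some $Q_B$ is followed by a geodesic of $B$, by Lemma \ref{lem:block}. Insert the orbit vertices of that geodesic between $f$ and $f'$. Consecutive thin vertices lie in the same thin component, so the resulting sequence has the required form.

Finally, if two orbits in $Z$ are at bounded distance, move one equivariantly onto the other and increase $D$.
\end{proof}

\section{Convergence of Hausdorff dimensions}\label{sec:count}

We now prove Theorem \ref{thm:main}. For $N=2$, (H) always holds. If $N=3$ and (H) fails, then $\dthick=2$, and \eqref{eq:main} follows from Corollary \ref{cor:lower}. So we assume (H).

\subsection{Counting geodesics}

Fix $s>\max(\dthick,\dthin)$. By Corollary \ref{cor:lower}, the first item amounts to $\lim_\omega\delta(\Gamma_k)\le s$. We use the notation of Theorem \ref{thm:structure} and a large parameter $L$. \emph{No constant $C$ below depends on $L$.}

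Call $z\in\Gamma x^i$ \emph{rich} if the geometric limit $G^i$ at $x^i$ is non-elementary. Then
\begin{equation}\label{eq:rich}
n(y)\le Ce^{2s\,d(y,z)}\quad\text{for all }y.
\end{equation}
Indeed, two elements of bounded displacement at $z$ generate a non-elementary group. If $n(y)>1$, one of them, say $b$, moves the thin component of $y$, and we apply \eqref{eq:thin} to $y$ and $by$. In the same way, \eqref{eq:rich} holds for all $z\in\Gamma x^1$ with a constant $C_k$.

\medskip\noindent\textbf{Steps and their costs.}
Let $d(x^1,gx^1)\le R$. Let $(z_j)$ follow $\sigma=[x^1,gx^1]$, with times $t_j$, as in Theorem \ref{thm:structure}. Extract a subsequence as follows. From an index $j$, go to the last index $j'$ with $t_{j'}\le t_j+L$, then to $j'+1$, and repeat. This leaves $m\le m_0:=2R/L+2$ steps, each with its time interval.

Points of $Z$ at distance at most $L+2D$ from each other have the form $\gamma x^i,\gamma h_kx^i$ with $h\in G^i$. If $G^i$ is elementary and $h\neq1$, a fixed non-trivial element of $G^i$ shows that both points are moved a bounded amount by elements of the same elementary group. So there is $D'$, independent of $L$, such that each step $(z,z')$ is of one of three kinds.
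\begin{itemize}
\item A \emph{rich step}: $z$ and $z'$ are rich and $d(z,z')\le L+2D$. Its \emph{cost} is $s$ times its duration.
\item A bridge, or a step with $z=z'$. Its cost is $0$.
\item An \emph{elementary step}: for some maximal elementary $E$, each of $z,z'$ is moved by at most $D'$ by a non-trivial element of $E$.
\end{itemize}
For an elementary step, choose $y\in[z,z']$ within a universal distance of both $[z,\xi_E)$ and $[z',\xi_E)$. Call the step \emph{deep} if $n_E(y)>C_1$, where $C_1$ is a large constant. Its cost is $\log n_E(y)$ if it is deep, and $0$ otherwise.

\begin{lemma}\label{lem:choices}
Given $z$, the steps from $z$ of duration at most $u$ and cost at most $v$ have at most $C(1+u)^2e^v$ possible endpoints.
\end{lemma}

\begin{proof}
For rich steps this holds because $s>\delta(G^i)$. For bridges it is clear. Consider elementary steps. By \eqref{eq:pack}, there are boundedly many $\Gamma$-orbits of pairs $(z',E)$ in which $z'\in Z$ is moved by at most $D'$ by a non-trivial element of $E$. So $z$ leaves boundedly many choices of $E$. As $E$ is its own normalizer, $z'$ then lies in one of boundedly many orbits $Ez''$.

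Write $z'=az''$. Parametrize the rays from $z$ and $z''$ to $\xi_E$ as $z(t)$ and $z''(t)$. There are integers $0\le t,t'\le u+C$ such that $y$ is within bounded distance of both $z(t)$ and $az''(t')$. Then $n_E(z(t))\le Cn_E(y)\le Ce^v$. By \eqref{eq:pack}, each such pair $(t,t')$ leaves at most $Ce^v$ values of $a$.
\end{proof}

\begin{lemma}\label{lem:cost}
The total cost is at most $sR+Cm+C_k$.
\end{lemma}

\begin{proof}
Mark on $\sigma$ its two ends and the time interval of each rich step. For each deep step, also mark a time $\tau$ in its interval with $d(y,\sigma(\tau))\le D$. The marks leave at most $m+1$ gaps. Charge half the cost of each deep step to each of the two adjacent gaps.

Suppose that a gap of length $w$ lies between two deep steps, with points $y\in U(E)$ and $y'\in U(E')$. Some $z_j$ lies within $2D$ of $[y,y']$, and $n(z_j)$ is bounded. By \eqref{eq:between}, $E\ne E'$ if $C_1$ is large enough. So by \eqref{eq:thin} the gap is charged at most $sw+C$.

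By \eqref{eq:rich}, the same holds for a gap between a deep step and a rich step. It holds with $C_k$ in place of $C$ for the first and last gaps. The gaps and the rich intervals have total length at most $R$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of the first item of Theorem \ref{thm:main}]
Round the durations and costs up to integers $u_j,v_j$. Then $\sum u_j\le R+m_0$ and $\sum v_j\le sR+Cm_0+C_k$. By Lemma \ref{lem:choices}, given values of these integers allow at most $\prod_jC(1+u_j)^2e^{v_j}$ elements $g$. So for any $\eta>0$, the number of $g$ with $d(x^1,gx^1)\le R$ is at most
$$e^{\eta(R+m_0)+(1+\eta)(sR+Cm_0+C_k)}\sum_{m\le m_0}\Big(C\sum_{u,v\ge0}(1+u)^2e^{-\eta(u+v)}\Big)^m.$$
Let $R\to\infty$. We obtain $\delta(\Gamma_k)\le\eta+(1+\eta)s+C(\eta)/L$ for almost every $k$. Take the limit along $\omega$, then let $L\to\infty$, and finally $\eta\to0$.
\end{proof}

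\subsection{When the dimension tends to zero}

\begin{proof}[Proof of the second item of Theorem \ref{thm:main}]
All geometric limits are now elementary. Since $\delta(\Gamma)<1/2$, the group $\Gamma$ has no parabolics. From the definition of $Y$, a block $B$ is then one of the following:
\begin{itemize}
\item a point;
\item a translate of an orbit $\langle h_k\rangle x^i$, with $h$ loxodromic;
\item a thin component $U(E)$ together with its adjacent orbit vertices, with $\Gamma_B=E$.
\end{itemize}
In the last two cases we call $B$ \emph{cyclic}. Every point of $Q_B$ is then moved a bounded amount by some non-trivial element of $\Gamma_B$.

Let $R_B$ be the largest distance from a point of $Q_B$ to the axis of $\Gamma_B$. It is bounded in the second case. In the third case, a generator of $E$ has translation length at most $Ce^{-R_B}$, so $n\ge ce^{R_B}$ on the axis.

Build a tree $T_k$ from the network of Lemma \ref{lem:long}. Keep the edges, and replace each cyclic block by a copy of its axis, joined to each foot by a copy of the perpendicular from that foot. The action of $\Gamma$ on $T_k$ is free and cocompact, and the natural map $T_k\to\H^N$ is equivariant and $1$-Lipschitz.

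Let $v\in T_k$ be a foot, with image $x$. The corners of the broken line from $x$ to $gx$ follow the geodesic at bounded distance, and its edges have length at least $L_k$. So its length is at most $(1+o(1))d(x,gx)+C$. The distance $d_{T_k}(v,gv)$ exceeds this length by at most $2R_B$ for each cyclic block $B$ that the line meets.

Let $B'$ be the next cyclic block after $B$, and let $w\ge L_k$ be the length of the line between them. We claim that $R_B=o(w)$, uniformly. We may assume that $B$ is of the third kind. Let $y$ be the projection to its axis of the foot where the line leaves $Q_B$. Some $b\in\Gamma_{B'}\setminus\{1\}$ satisfies $d(y,by)\le2(R_B+w)+C$. Since the network is a tree with trivial edge stabilizers, $b\notin\Gamma_B$. As $\dthin=0$, inequality \eqref{eq:thin} for $y$ and $by$ gives
$$R_B\le2s(R_B+w)+C(s)\quad\text{for every }s>0.$$
This proves the claim. The last cyclic block contributes at most $C_k$. Therefore
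$$d(x,gx)\le d_{T_k}(v,gv)\le(1+o(1))\,d(x,gx)+C_k\quad\text{for all }g\in\Gamma_k.$$
All the assertions follow.
\end{proof}

\begin{remark}\label{rem:CG}
Theorem \ref{thm:CG} is recovered as follows. If $\rho_\infty$ is Schottky, the local-to-global principle in the rescaled spaces shows that $\rho_k$ is Schottky with exponent $O(1/r_k)$. By Corollary \ref{cor:lower}, $\dthick=\dthin=0$. So the length functions of the trees $r_k^{-1}T_k$ converge to that of $\rho_\infty$. The critical exponent is continuous on the space of free simplicial actions on metric trees \cite{KN}, which gives the result.
\end{remark}

\subsection{Dimensions two and three}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Let $a$ generate a maximal elementary subgroup, with complex length $\ell+i\theta$ and $\ell<\epsilon$. Its thin component is a tube of some radius $R$. On the axis, $n$ is comparable to $1/\ell$. So \eqref{eq:thin} implies the stated inequality.

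For the converse, a point $x$ at distance $\varrho$ from the axis satisfies
$$\sinh^2\tfrac{d(x,a^jx)}2=\cosh^2\!\varrho\,\sinh^2\tfrac{j\ell}2+\sinh^2\!\varrho\,\sin^2\tfrac{j\theta}2.$$
Hence $n_{\langle a\rangle}(x)$ is comparable to the number of points of modulus at most $e^{-\varrho}$ in the lattice $\Z(\ell+i\theta)+2\pi i\Z$. If $\lambda_1,\lambda_2$ are the successive minima, this number is comparable to $\prod_j\max(1,e^{-\varrho}/\lambda_j)$, whose logarithm is convex in $\varrho$. Put $h=\log(1/\ell)$. At depth $u=R-\varrho$ in the tube, we get $\log n(x)\le\frac uRh+C$.

Take two tubes at distance $w$, with data $(R,h)$ and $(R',h')$. We need
$$\tfrac uRh+\tfrac{u'}{R'}h'\le2s(u+u'+w)+C\quad\text{on }[0,R]\times[0,R'].$$
It is enough to check the corners. At $(0,0)$ it is trivial, and at $(R,R')$ it is the hypothesis. Let $b$ preserve the second tube and move by $\epsilon$ its boundary point closest to the first tube. Then $d(A_a,bA_a)\le2(R+w)+\epsilon$. The hypothesis for $a$ and $bab^{-1}$ gives the corner $(R,0)$. The last corner is symmetric.
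\end{proof}

\begin{example}[Example \ref{ex:pants}, continued]\label{ex:pants2}
By the hexagon formula, $d(A_a,A_b)=(2+\lambda)k+O(1)$. Let $\beta$ be the perpendicular bisector of the shortest segment between these axes. The lines $a^j\beta$ are at mutual distance at least $\lambda k-O(1)$, and so are the lines $b^j\beta$. By ping-pong, the translates of $\beta$ are disjoint and dual to the Bass--Serre tree. A fixed non-zero power of $a$ or $b$ moves the midpoint of the segment by $\lambda k+O(1)$. This gives $r_k\sim\lambda k$ and the stated limit tree.

An element of bounded displacement at $x$ stabilizes the complementary region containing $x$, so $\dthick=0$. Distinct translates of the two axes are at distance at least $d(A_a,A_b)$. Proposition \ref{prop:low} gives
$$\dthin=\lim_k\frac{k+k}{2(2+\lambda)k}=\frac1{2+\lambda}.$$
This does not depend on $\omega$, so the whole sequence of dimensions converges to it.
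\end{example}

\section{A counterexample in high dimension}

Theorem \ref{thm:counter} rests on a version of the Rips construction \cite{Rips} in real hyperbolic space. Branched covers and descending links are used as in \cite{BB,Brady}.

\subsection{Reflection groups}

The right-angled Coxeter group $W(\mathcal K)$ of a finite simple graph $\mathcal K$ is generated by one involution for each vertex, with adjacent generators commuting.

\begin{lemma}\label{lem:spheres}
Every finite simple graph $\mathcal K$ has a regular cover $\tilde{\mathcal K}$ of prime degree such that no simple cycle of $\mathcal K$ lifts, and $W(\tilde{\mathcal K})$ is isomorphic to a discrete convex cocompact subgroup of some $\Isom\H^N$.
\end{lemma}

\begin{proof}
Let $V$ and $E$ be the sets of vertices and edges. Orient the edges, and let $\partial:\Z^E\to\Z^V$ be the boundary map. Consider the cover with vertex set $V\times\Z^E$ in which $(h,u)$ is adjacent to $(h',u+e)$ when $e$ goes from $h$ to $h'$. For small $\eta>0$, the form $q(z)=|z|^2-\eta|\partial z|^2$ is positive definite. For $\lambda>0$, put
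$$\kappa\big((h,u),(h',u')\big)=e^{-\lambda q(u'-u)}\quad\text{if }\partial u-h=\partial u'-h',$$
and $\kappa=0$ otherwise. This kernel is positive semidefinite. It equals $\kappa_1=e^{-\lambda(1-2\eta)}$ on adjacent pairs, and is at most $\kappa_2=e^{-\lambda(2-2\eta)}$ on other pairs of distinct vertices. Choose $\lambda$, and then $\tau>0$, so small that
$$1+\tau-\kappa_2>2(1+\tau-\kappa_1).$$
Replace by $0$ the entries with $u'-u\notin[-m,m]^E$, where $m\ge1$ is so large that they sum to at most $\tau$ in each row. Add $\tau$ on the diagonal. The kernel remains positive semidefinite.

Choose a prime $p$ and a homomorphism $\Z^E\to\Z/p$ injective on $[-m,m]^E$. It defines a quotient cover $\tilde{\mathcal K}$ with vertex set $V\times\Z/p$, to which no simple cycle lifts. Summing $\kappa$ over the fibres gives a kernel on $\tilde{\mathcal K}$. It is positive semidefinite, as one sees by averaging over large boxes in the abelian deck group. Each sum has at most one non-zero term. After rescaling, it is therefore the Gram matrix of points of some $\R^{N-1}$ whose squared distances are $2$ for adjacent pairs and more than $4$ for all other pairs.

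The unit balls about these points have orthogonal boundaries when adjacent, and disjoint closures otherwise. By Poincar\'e's theorem, the reflections in the corresponding hyperplanes generate a discrete copy of $W(\tilde{\mathcal K})$. At each point of the closure of the fundamental polyhedron in $\H^N\cup\partial\H^N$, the walls are pairwise orthogonal. So this closure misses the limit set, and the group is convex cocompact.
\end{proof}

\subsection{A finitely generated kernel}

\begin{proposition}\label{prop:rips}
There are a convex cocompact Kleinian group $L$ and a homomorphism $L\to\F_2\times\F_2$ with finitely generated kernel and with image of finite index.
\end{proposition}

\begin{proof}
Call \emph{letters} the four standard generators of $\F_2\times\F_2$ and their inverses. Make a list of relations $xy=x'y'$. It contains $xy=xy$ twice for each pair of letters with $y\ne x^{-1}$. It also contains $xy=yx$ for each pair of letters from different factors.

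Let $\Phi$ be a finite group, with elements $\alpha,\beta,\gamma$ chosen for each relation. Let $X_0$ be the square complex with one vertex, with oriented edges $x_t$ for each letter $x$ and each $t\in\Phi$, where $(x^{-1})_t=x_t^{-1}$, and with squares
$$x_t\,y_{t\beta}=x'_{t\alpha}\,y'_{t\gamma}\qquad(t\in\Phi).$$
Crossing the four corners of a square in the link multiplies the index by $w_1=\alpha$, $w_2=\alpha^{-1}\gamma$, $w_3=\gamma^{-1}\beta$ and $w_4=\beta^{-1}$. Suppose first that all the $\alpha,\beta,\gamma$ form a free basis. A non-empty cyclically reduced word of length at most $4$ in the $w_i$ is then trivial only if it is a cyclic permutation of some $(w_1w_2w_3w_4)^{\pm1}$. This word is not read along a path in the link, because $w_1$ ends at the letter $x'$ while $w_2$ starts at $x'^{-1}$.

Now take such a free basis in $\SL_2(\Z)$, and let $\Phi$ be $\SL_2$ modulo a large prime. The link then has girth at least $5$. By strong approximation \cite{MVW}, any two of the $\alpha$'s generate $\Phi$. So the initial corners of the squares of the two relations $xy=xy$ form a connected graph $\mathcal D_{xy}$ on the vertices $x_t$, and this graph contains a cycle.

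The complex $X_0$ is compact and non-positively curved, and its fundamental group is hyperbolic. By Agol \cite{Agol} and Haglund and Wise \cite{HW}, it has a finite cover $X_1$ without loop edges whose hyperplanes are embedded and neither self-osculate nor inter-osculate. In other words, colouring each edge by its hyperplane identifies every vertex link with an induced subgraph of the crossing graph $\mathcal K$ of the hyperplanes.

Take $\tilde{\mathcal K}$ from Lemma \ref{lem:spheres}, and define $X_2$ with the same vertices as $X_1$. Each edge gets one copy for each lift of its colour. Each square gets one copy for each lift of the edge of $\mathcal K$ joining its two colours. The links of $X_2$ are the full preimages of those of $X_1$, so they are induced subgraphs of the triangle-free graph $\tilde{\mathcal K}$. The colours thus define a local isometry from the universal cover of $X_2$ to the Davis complex of $W(\tilde{\mathcal K})$, which is an embedding with convex image. Hence $L=\pi_1X_2$ is a torsion-free quasi-convex subgroup of $W(\tilde{\mathcal K})$, and so it is convex cocompact.

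Reading letters defines $L\to\F_2\times\F_2$, with image of finite index. Take an edge loop in the kernel. The \emph{height} of one of its vertices is the word length $|q|$ of the element $q$ read so far. Suppose that the maximal height is at least $2$, and consider a vertex where it is attained. The two edges of the loop leaving that vertex carry letters $x$ with $|qx|<|q|$.

For such an $x$, choose $y$ with $|qxy|=|q|-2$. The preimage of $\mathcal D_{xy}$ in the link is connected, because the degree is prime and no simple cycle lifts. Two different such letters lie in different factors, and are joined by corners of commutation squares. So the two edges are joined by a chain of squares whose other vertices are all lower. Push the loop across these squares and repeat. We reach a loop of height at most $1$. Such loops lie in a fixed finite subgraph of the cover associated with the kernel, so the kernel is finitely generated.
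\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

View $\F_2$ as a subgroup of finite index of $\SL_2(\Z)$, and let $\Pi<\SL_2(\Z)^2$ be the image of $L$. Let $p_k$ be the $k$-th odd prime, and consider Mihailova's fibre product
$$M_k=\{(u,v)\in\SL_2(\Z)^2:\ u\equiv v\bmod p_k\}.$$
The principal congruence subgroup of level $p_k$ is the normal closure of boundedly many elements $w$ \cite{BM}. The group $M_k$ is generated by the diagonal and the $(w,1)$, so it has bounded rank. So does $M_k\cap\Pi$, which has bounded index in it. By Proposition \ref{prop:rips}, the preimage $\Gamma_k<L$ has bounded rank too. It has finite index in $L$, so $\delta(\Gamma_k)=\delta(L)$. The function $n$ of $L$ is bounded, so $\dthin=0$.

The base point of a non-trivial geometric limit stays at bounded distance from $Lo$. Such a limit is therefore conjugate to a group
$$G=\{g\in L:\ g\in l_k\Gamma_kl_k^{-1}\text{ for almost every }k\},\qquad l_k\in L.$$
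It contains the kernel of $L\to\Pi$, so $\Pi$ acts on $L/G$. The subgroup $\Pi\cap(\F_2\times1)$ is non-abelian, free and normal in $\Pi$. It meets each conjugate of $M_k$ only in elements that are trivial modulo $p_k$. Hence it acts freely on $L/G$. So there are a finite set $S\subset L$ and $\eta>0$, independent of $G$, such that no unit vector of $\ell^2(L/G)$ is moved by less than $\eta$ by all the elements of $S$.

We conclude with the quantitative amenability theorem of Coulon, Dal'Bo and Sambusetti \cite{CDS}; see also \cite{CDST}. For a non-elementary convex cocompact group $L$ and any $S,\eta$, it gives $\eta'>0$ such that $\ell^2(L/G)$ has such a vector whenever $\delta(G)>\delta(L)-\eta'$. Therefore $\dthick<\delta(L)$. \qed

\end{document}
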